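\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}
\newenvironment{alphitems}{\begin{enumerate}[\rm (a)]}{\end{enumerate}}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Hilbert}{{\mathfrak H}}
\newcommand{\ints}{{\mathbb Z}}
\newcommand{\posints}{{\mathbb N}}
\newcommand{\Tensor}{\hat{\otimes}}
\DeclareMathOperator*{\Av}{Av}
\title{$\B(E)$ is never amenable for a symmetric space $E$, commutative or not}
\author{Claude}
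\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that $\B(E)$ is not amenable, nor even approximately amenable, if $E$ is an infinite-dimensional symmetric space of sequences, functions, or measurable operators that has order continuous norm or the Fatou property. This includes the Schatten classes and the commutative and non-commutative Orlicz and Lorentz spaces. The same conclusion holds for every infinite-dimensional $C^*$-algebra, predual of a von Neumann algebra, or complemented subspace of a non-commutative $L^p$-space with $p\in(1,\infty)$. A second argument, which needs neither expanders nor property $(T)$, shows that for $p\neq2$ the algebra $\B(\ell^p)$ and its non-commutative analogues are not $n$-amenable for any $n$.
\end{abstract}

\section*{Introduction}

In \cite{Joh}, B.\ E.\ Johnson asked whether the algebra $\B(E)$ of all bounded operators on an infinite-dimensional Banach space $E$ can be amenable. The space of S.\ A.\ Argyros and R.\ G.\ Haydon (\cite{AH}) shows that it can. That space is designed to have very few operators, however, and it leaves open the part of the problem that concerns the spaces met in analysis:
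\begin{quote}
\textit{Does $\B(E)$ fail to be amenable for all the classical spaces of sequences, functions, and operators?}
\end{quote}

For Hilbert space, the answer comes from the theory of nuclear $C^*$-algebras. C.\ J.\ Read settled the case of $\ell^1$ (\cite{Rea}). G.\ Pisier recast Read's proof in terms of expanders (\cite{Pis}), and N.\ Ozawa found an argument that treats $\ell^1$, $\ell^2$, and $\ell^\infty$ together (\cite{Oza}). Building on this and on joint work with M.\ Daws (\cite{DR}), V.\ Runde proved in \cite{Run} that $\B(\ell^p(E))$ is not amenable if $p\in(1,\infty)$ and $E$ is an ${\cal L}^p$-space. Tsirelson's space is dealt with in \cite{BG}, and Y.\ Choi showed that $\B(L^1[0,1])$ is not even approximately amenable (\cite{Cho}). The preprint \cite{DN} announced the non-amenability of $\B(E)$ for all infinite-dimensional reflexive $E$ with the approximation property, the reflexive Schatten classes among them. To our knowledge it has been withdrawn. We make no use of it, and we assume neither reflexivity nor the approximation property.

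The proofs in \cite{Oza} and \cite{Run} work one coordinate at a time, in order to produce almost invariant matrices of bounded rank. Spaces of operators have no comparable coordinates: for $p\neq 2$, the Schatten class $S^p$ is not even complemented in a Banach lattice (\cite{GoL}).

In this paper, we answer the question for symmetric spaces, commutative or not (Theorem \ref{main}). We also answer it for preduals of von Neumann algebras and complemented subspaces of reflexive non-commutative $L^p$-spaces (Corollary \ref{list}), and for $C^*$-algebras (Proposition \ref{cstar}). In each case $\B(E)$ is not even approximately amenable. The main step is Theorem \ref{crit}. It applies to every space with a non-commutative version of local unconditional structure, and it says that an approximate diagonal for $\B(E)$ forces each complemented symmetric subspace of $E$ to be Hilbertian. The use of expanders and of the Mazur map comes from \cite{Pis} and \cite{Oza}. The new ingredient is a family of cut-off operators that varies slowly along the expander (Lemma \ref{cut}).

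In the last section, we strengthen the theorems of Read and Runde in another direction. For $p\neq2$, the algebra $\B(\ell^p)$ has non-zero Hochschild cohomology with dual coefficients in \emph{every} degree, and so does $\B(L^p(M))$ for each infinite-dimensional von Neumann algebra $M$ (Theorem \ref{higher}). In degree one, this gives a short proof of the non-amenability of $\B(\ell^p)$ for $p \neq 2$ in which no group or graph appears.

\section{Amenable and approximately amenable Banach algebras}

All spaces are complex, and $\Tensor$ denotes the projective tensor product. For a Banach algebra $\A$, let $\Delta:\A\Tensor\A\to\A$ be the multiplication map. We only need the unital case of the following notions.

\begin{definition}\label{amdef}
A unital Banach algebra $\A$ is \emph{approximately amenable} if there is a net $(\boldsymbol d_\alpha)$ in $\A\Tensor\A$ such that
\[
 \Delta\boldsymbol d_\alpha\to1\qquad\text{and}\qquad a\cdot\boldsymbol d_\alpha-\boldsymbol d_\alpha\cdot a\to0\quad(a\in\A).
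\]
It is \emph{amenable} if the net can be chosen bounded.
\end{definition}

Approximate amenability was introduced in \cite{GhL} in terms of derivations. For the equivalence with Definition \ref{amdef}, see \cite{GLZ} and \cite{GZ}.

\begin{lemma}\label{amlem}
Let $\A$ be unital and approximately amenable, let $U_1,\dots,U_m\in\A$, and let $\epsilon>0$. Then there is $\boldsymbol d=\sum_{k=1}^ra_k\otimes b_k\in\A\otimes\A$ with
\[
 \sum_{k=1}^ra_kb_k=1\qquad\text{and}\qquad\|U_j\cdot\boldsymbol d-\boldsymbol d\cdot U_j\|_{\A\Tensor\A}<\epsilon\quad(j=1,\dots,m).
\]
\end{lemma}

\begin{proof}
Take an algebraic tensor $\boldsymbol d'$ close to $\boldsymbol d_\alpha$ for a large $\alpha$, and set $\boldsymbol d:=\boldsymbol d'+(1-\Delta\boldsymbol d')\otimes1$.
\end{proof}

Following \cite{Pat}, we call $\A$ \emph{$n$-amenable} if the continuous Hochschild cohomology group ${\cal H}^n(\A,Y)$ vanishes for every dual Banach $\A$-bimodule $Y$. For $n=1$, this is amenability. The property is unchanged if $\A$ is replaced by its opposite algebra $\A^{\rm op}$.

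\section{Non-commutative local unconditional structure}

By $(M,\tau)$ we mean a von Neumann algebra with a normal, faithful, semifinite trace. Let $\F(M)$ be the ideal of those $x\in M$ whose support has finite trace. For a $\tau$-measurable operator $x$ and $t\geq0$, let $e_t(x)$ be the spectral projection of $|x|$ for $(t,\infty)$. The singular value function of $x$ is $\mu_s(x):=\inf\{t:\tau(e_t(x))\leq s\}$. We set
\[
 [x,y]:=\int_0^\infty\mu_s(x)\mu_s(y)\,ds.
\]
We use the following facts from \cite{FK}. The bracket is subadditive in each variable, $\mu(x^*)=\mu(x)$, and $\tau(e_t(x))\leq s$ whenever $t\geq\mu_s(x)$. Moreover, for $w\in M$ and a projection $P\in M$,
\begin{equation}\label{FK}
 \|xwy\|_1\leq\|w\|\,[x,y]\qquad\text{and}\qquad\|Px\|_1\leq\int_0^{\tau(P)}\mu_s(x)\,ds.
\end{equation}

Let $\Omega$ be $(0,1)$ or $(0,\infty)$ with Lebesgue measure, or $\posints$ with counting measure. A \emph{symmetric space} on $\Omega$ is a non-zero Banach space $X$ of measurable functions such that $g\in X$ and $\mu(f)\leq\mu(g)$ imply $f\in X$ and $\|f\|\leq\|g\|$. \emph{We always suppose that $X$ has order continuous norm or the Fatou property.} Every space with a symmetric basis is isomorphic to one of this kind.

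We say that $(M,\tau)$ is \emph{modelled on} $\Omega$ in either of two cases:
\begin{itemize}
\item $\Omega$ is an interval, $M$ has no minimal projections, and $\tau(1)$ is the length of $\Omega$;
\item $\Omega=\posints$, and $M$ is atomic and infinite-dimensional with all minimal projections of trace one.
\end{itemize}
The symmetric space $X(M)$ then consists of the $\tau$-measurable $x$ with $\mu(x)\in X$, normed by $\|\mu(x)\|_X$; in the atomic case, $\mu(x)$ is read as a sequence. For $M=L^\infty(\Omega)$ we get $X$ itself, and for $M=\B(\ell^2)$ the corresponding symmetrically normed ideal. The algebra $M$ contains a trace preserving copy of $L^\infty(\Omega)$, possibly with a smaller identity. The associated conditional expectation shows that $X$ is complemented in $X(M)$.

\begin{definition}\label{lust}
A Banach space $E$ has \emph{non-commutative local unconditional structure} (\emph{nc-l.u.st.}) with constant $C$ if the following holds. For all finite-dimensional subspaces $F\subset E$ and $G\subset E^*$ and each $\delta>0$, there are $(M,\tau)$ and linear maps $J:F\to\F(M)$ and $J':G\to\F(M)$ such that, for $x\in F$ and $y\in G$,
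\[
 [Jx,J'y]\leq C\|x\|\|y\|\qquad\text{and}\qquad|\tau(Jx\,J'y)-\langle x,y\rangle|\leq\delta\|x\|\|y\|.
\]
\end{definition}

\begin{lemma}\label{perm}
Let $E$ be a Banach space.
\begin{items}
\item $E$ has nc-l.u.st.\ if and only if $E^*$ does.
\item Suppose that there is $C$ with the following property. For each finite-dimensional $F\subset E$, the inclusion $F\to E$ is a norm limit of maps $\beta\alpha$, where $\alpha:F\to Z$ and $\beta:Z\to E$ satisfy $\|\alpha\|\|\beta\|\leq C$ and $Z$ has nc-l.u.st.\ with constant $C$. Then $E$ has nc-l.u.st. In particular, nc-l.u.st.\ passes to complemented subspaces.
\item If $E_1,\dots,E_m$ have nc-l.u.st.\ with constant $C$, then every $1$-unconditional direct sum of them has nc-l.u.st.\ with constant $C+1$.
\end{items}
\end{lemma}

\begin{proof}
Definition \ref{lust} is symmetric in $F$ and $G$, so (i) follows from the principle of local reflexivity. For (ii), compose the maps for $\alpha F\subset Z$ and $\beta^*G\subset Z^*$ with $\alpha$ and $\beta^*$.

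For (iii), we may suppose that $F=\bigoplus_iF_i$ and $G=\bigoplus_iG_i$. Choose $(M_i,\tau_i)$, $J_i$, and $J_i'$ for each summand. For $\Lambda>1$, equip $\bigoplus_iM_i$ with the trace $\bigoplus_i\Lambda^i\tau_i$, and set $J:=\bigoplus_i\Lambda^{-i/2}J_i$ and $J':=\bigoplus_i\Lambda^{-i/2}J_i'$. Then $\tau(Jx\,J'y)=\sum_i\tau_i(J_ix_i\,J_i'y_i)$. Expand $[Jx,J'y]$ by subadditivity. The diagonal terms add up to at most $C\sum_i\|x_i\|\|y_i\|\leq C\|x\|\|y\|$. The term with indices $i<l$ is at most $\Lambda^{(i-l)/2}\|J_ix_i\|_{L^1(\tau_i)}\|J_l'y_l\|_\infty$, and similarly for $i>l$. It remains to take $\Lambda$ large.
\end{proof}

\begin{proposition}\label{examples}
The following spaces have nc-l.u.st.:
\begin{items}
\item the symmetric spaces $X(M)$;
\item the spaces $L^p(M)$, for any von Neumann algebra $M$ and $p\in[1,\infty)$;
\item $C^*$-algebras;
\item Banach lattices;
\item $\ell^p(E)$, if $p\in[1,\infty)$ and $E$ has nc-l.u.st.
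\end{items}
\end{proposition}

\begin{proof}
(i) Let $E=X(M)$, and let $E^\times$ be its K\"othe dual. By \cite{DDP}, we have $[x,y]\leq\|x\|\|y\|$ and $\tau(xy)=\tau(yx)$ for $x\in E$ and $y\in E^\times$. Furthermore, $E^*=E^\times$ if the norm is order continuous, and $E=E^{\times\times}$ if $E$ has the Fatou property. In the second case, $E$ is the range of a bounded projection $\Pi$ on $(E^\times)^*$, by the non-commutative Yosida--Hewitt decomposition (\cite{DP}). Applying $\Pi^*$ and then local reflexivity, we obtain a map $G\to E^\times$ of norm at most $2\|\Pi\|$ that preserves the pairing with $F$. In both cases we may therefore suppose that $G\subset E^\times$.

Since $F$ is a finite-dimensional space of $\tau$-measurable operators, $1$ lies in the strong closure of the set of projections $e$ of finite trace with $Fe\subset M$. The same holds for projections $e'$ of finite trace with $Ge'\subset M$. Set $Jx:=xe$ and $J'y:=ye'$, so that $[Jx,J'y]\leq[x,y]$. As $xey$ and $yx$ are integrable,
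\[
 \lim_{e\to1}\lim_{e'\to1}\tau(xeye')=\lim_{e\to1}\tau(eyx)=\tau(xy).
\]
Suitable $e$ and $e'$ thus give the required maps.

(ii) Compressing by a projection that supports all of $F$, we may suppose that $M$ is $\sigma$-finite. By Haagerup's reduction theorem (\cite[Theorem 3.1]{HJX}), $L^p(M)$ is then complemented in the closure of an increasing union of $L^p$-spaces of finite traces. By the proof of (i), these have nc-l.u.st.\ with constant $1$. Now apply Lemma \ref{perm}(ii).

(iii) The dual of a $C^*$-algebra has the form $L^1(M)$, so Lemma \ref{perm}(i) applies.

(iv) and (v) follow from Lemma \ref{perm}(ii) and (iii). For (iv), recall that the inclusions of finite-dimensional subspaces into a Banach lattice factor uniformly through finite-dimensional spaces with $1$-unconditional bases (see \cite{GoL}).
\end{proof}

\section{Expanders revisited}

For $n\in\posints$, let $V_n:=(\ints/2^n\ints)^2$, and consider the permutations
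\[
 g_1(a,b)=(a+1,b),\quad g_2(a,b)=(a,b+1),\quad g_3(a,b)=(a+b,b),\quad g_4(a,b)=(a,a+b).
\]
Joining each $v$ to $g_jv$ gives Margulis' expander graphs. Lipschitz constants refer to the graph metric, in which a ball of radius $R$ has at most $9^R$ points. We write $\Av_v$ for the average over $V_n$, and $\bar f:=\Av_vf_v$.

The pair $(\operatorname{SL}(2,\ints)\ltimes\ints^2,\ints^2)$ has property $(T)$ (\cite[Section 4.2]{BHV}). Hence there is $\gamma$, independent of $n$, such that $\Av_v\|f_v-\bar f\|\leq\gamma$ for every $1$-Lipschitz map $f$ from $V_n$ into a Hilbert space. The following extension is essentially contained in the appendix of \cite{Oza}.

\begin{lemma}\label{conc}
There is $\kappa>0$ such that $\Av_v\|f_v-\bar f\|_1\leq\kappa$ for all $n$, all $(M,\tau)$, and all $1$-Lipschitz maps $f:V_n\to L^1(M)$.
\end{lemma}

\begin{proof}
Let $\Phi(u|x|):=u|x|^{1/2}$ be the Mazur map. By \cite{Ric}, there is a universal constant $K$ such that, on the unit ball of $L^1(M)$,
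\[
 K^{-1}\|x-y\|_1\leq\|\Phi x-\Phi y\|_2\leq K\|x-y\|_1^{1/2}.
\]
We may suppose that $\bar f=0$ and $m:=\Av_v\|f_v\|_1>0$. Set $u_v:=f_v/\max\{m,\|f_v\|_1\}$. Since $v\mapsto\|f_v\|_1$ is $1$-Lipschitz, $\Av_v\|f_v-mu_v\|_1\leq\gamma$. The map $u$ is $\frac2m$-Lipschitz, so the Hilbert space estimate for $\Phi\circ u$ gives $\Av_{v,w}\|u_v-u_w\|_1\leq2\gamma K^2(2/m)^{1/2}$. Therefore
\[
 m\leq\Av_{v,w}\|f_v-f_w\|_1\leq2\gamma+2\gamma K^2(2m)^{1/2},
\]
which bounds $m$.
\end{proof}

The next lemma is a quantitative splitting in the spirit of Kadec and Pe{\l}czy\'nski. At little cost against a given $f$, it confines the spectral layers of a whole family of operators to one chain of projections.

\begin{lemma}\label{cut}
Let $r,R,N\in\posints$, let $f\in\F(M)$, and let $y_{k,v}\in\F(M)$ for $k=1,\dots,r$ and $v\in V_n$. Set
\begin{equation}\label{theta}
 \theta_i:=N\Av_v\sum_{k=1}^r\mu_{2^i/N}(y_{k,v})\qquad(i\in\ints).
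\end{equation}
Then there are an increasing family $(P_i)_{i\in\ints}$ of projections with $\tau(P_i)\leq2^i$ and positive contractions $(Q_v)_{v\in V_n}$ in $M$ such that:
\begin{items}
\item $v\mapsto Q_v$ is $\frac1R$-Lipschitz for the operator norm;
\item $\Av_v|\tau(fQ_v)|\leq(5r9^R/N)^{1/2}\|f\|_1$;
\item $e_t(y_{k,v})(1-Q_v)(1-P_i)=0$ for all $k$ and $v$ whenever $t\geq\theta_{i+1}$.
\end{items}
\end{lemma}

\begin{proof}
Let $\rho:=|f|$, and let $P_i:=e_t(\rho)$ with $t=\mu_{2^i}(\rho)$. Then $\tau(P_i)\leq2^i$. Set $p_i:=P_i-P_{i-1}$, and let $p_\infty$ be the kernel projection of $\rho$, so that $p_\infty+\sum_ip_i=1$. Since $\|\rho p_i\|\leq\mu_{2^{i-1}}(\rho)$,
\begin{equation}\label{dyadic}
 \sum_{i\in\ints}2^i\|\rho p_i\|\leq4\sum_{i\in\ints}\int_{2^{i-2}}^{2^{i-1}}\mu_s(\rho)\,ds=4\|f\|_1.
\end{equation}

For $l\geq0$, let $q_{v,i}^{(l)}\leq p_i$ be the supremum of the range projections of the operators $p_i\,e_{\theta_i}(y_{k,w})$, where $k=1,\dots,r$ and $w$ has distance at most $l$ from $v$. Define
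\[
 q_v^{(l)}:=p_\infty+\sum_{i\in\ints}q_{v,i}^{(l)}\qquad\text{and}\qquad Q_v:=\frac1R\sum_{l=0}^{R-1}q_v^{(l)}.
\]
Each $q_v^{(l)}$ is a projection commuting with all $P_i$.

If $v$ and $w$ are neighbours, then $q_v^{(l)}\leq q_w^{(l+1)}$. Hence $Q_v-Q_w\leq\frac1R(q_w^{(R)}-q_w^{(0)})\leq\frac1R$. Exchanging $v$ and $w$ gives (i).

For (ii), fix $i$, and call $w$ \emph{bad} if $\sum_k\mu_{2^i/N}(y_{k,w})>\theta_i$. By Markov's inequality, the bad vertices have proportion at most $1/N$. The vertices within distance $R$ of a bad one thus have proportion at most $9^R/N$, and for them we use $q_{v,i}^{(R)}\leq p_i$. If $w$ is not bad, then $\tau(e_{\theta_i}(y_{k,w}))\leq2^i/N$ for each $k$. So $\tau(q_{v,i}^{(R)})\leq r9^R2^i/N$ for all remaining $v$. It follows that
\[
 \Av_v\tau\big(\rho q_{v,i}^{(R)}\big)\leq\frac{9^R}N\big(\tau(\rho p_i)+r2^i\|\rho p_i\|\big).
\]
Since $Q_v^2\leq q_v^{(R)}$, summing over $i$ and using (\ref{dyadic}) gives $\Av_v\tau(\rho Q_v^2)\leq5r9^R\|f\|_1/N$. Now (ii) follows from the Cauchy--Schwarz estimate $|\tau(fQ_v)|^2\leq\|f\|_1\,\tau(\rho Q_v^2)$.

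Finally, let $t\geq\theta_{i+1}$ and $e:=e_t(y_{k,v})$. The sequence $(\theta_i)$ is non-increasing, so $e\leq e_{\theta_{i'}}(y_{k,v})$ for all $i'>i$. Hence $Q_vp_{i'}e=p_{i'}e$ for these $i'$. Also $Q_vp_\infty=p_\infty$. Summing, we get $(1-Q_v)(1-P_i)e=0$. As $Q_v$ and $P_i$ commute, taking adjoints gives (iii).
\end{proof}

From now on, let $\epsilon_0:=1/(24\kappa)$.

\begin{proposition}\label{key}
For all $r\in\posints$ and $B>0$, there is $N\in\posints$ with the following property. Let $n$ and $(M,\tau)$ be arbitrary, and let $x_{k,v},y_{k,v}\in\F(M)$, for $k=1,\dots,r$ and $v\in V_n$, satisfy:
\begin{alphitems}
\item $\sum_k[x_{k,v},y_{k,v}]\leq B$ and $\left|\sum_k\tau(x_{k,v}y_{k,v})-1\right|\leq\frac14$ for all $v$;
\item for each contraction $w\in M$, the maps $v\mapsto\sum_kx_{k,v}wy_{k,v}$ and $v\mapsto\sum_ky_{k,v}wx_{k,v}$ are $\epsilon_0$-Lipschitz into $L^1(M)$.
\end{alphitems}
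Then there is a linear map $S:\F(M)\to\ell^1(\ints,L^1(M))$ such that
\[
 \Av_v\sum_{k=1}^r\|Sx_{k,v}\|\geq\frac12\qquad\text{and}\qquad\|Sx\|\leq N^2\Av_v\sum_{k=1}^r[x,y_{k,v}]\quad(x\in\F(M)).
\]
\end{proposition}

\begin{proof}
Choose $R\geq B/\epsilon_0$, and then $N$ with $B(5r9^R/N)^{1/2}\leq\frac1{16}$.

Set $f_v:=\sum_kx_{k,v}y_{k,v}$, so that $\|f_v\|_1\leq B$. Apply Lemma \ref{cut} to $\bar f$ and the $y_{k,v}$ to obtain $(P_i)$ and $(Q_v)$. Together with Lemma \ref{conc}, this gives
\begin{equation}\label{first}
 \Av_v|\tau(f_vQ_v)|\leq\Av_v\|f_v-\bar f\|_1+\Av_v|\tau(\bar fQ_v)|\leq\kappa\epsilon_0+\frac1{16}.
\end{equation}

Next, set $h_v:=\sum_ky_{k,v}(1-Q_v)x_{k,v}$, so that $\|h_v\|_1\leq B$. For neighbours $v$ and $v'$, condition (b) with $w=1-Q_v$ and (\ref{FK}) yield
\[
 \|h_v-h_{v'}\|_1\leq\epsilon_0+B\|Q_v-Q_{v'}\|\leq2\epsilon_0.
\]
Apply Lemma \ref{cut} again, now to $\bar h$ and the $y_{k,v}^*$, to obtain $(P_i')$ and $(Q_v')$. The numbers $\theta_i$ are the same as before. As in (\ref{first}),
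\begin{equation}\label{second}
 \Av_v|\tau(h_vQ_v')|\leq2\kappa\epsilon_0+\frac1{16}.
\end{equation}
With $\tilde y_{k,v}:=(1-Q_v')y_{k,v}(1-Q_v)$, we have
\[
 \sum_k\tau(\tilde y_{k,v}x_{k,v})=\tau(f_v)-\tau(f_vQ_v)-\tau(h_vQ_v').
\]
Hence (a), (\ref{first}), and (\ref{second}) imply that
\begin{equation}\label{half}
 \Av_v\sum_k|\tau(\tilde y_{k,v}x_{k,v})|\geq\frac34-3\kappa\epsilon_0-\frac18=\frac12.
\end{equation}

The sequence $(\theta_i)$ is bounded, non-increasing, and zero for large $i$. Define
\[
 Sx:=\big((\theta_i-\theta_{i+1})P_ixP_i'\big)_{i\in\ints}.
\]
Fix $k$ and $v$, and let $y=u|y|$ be the polar decomposition of $y:=y_{k,v}$. Then $y=\int_0^\infty ue_t(y)\,dt$ and $ue_t(y)=e_t(y^*)u$. Thus $\tilde y_{k,v}=\int_0^\infty z_t\,dt$ with the contractions $z_t:=(1-Q_v')ue_t(y)(1-Q_v)$. By Lemma \ref{cut}(iii), used on both sides, $z_t=P_i'z_tP_i$ whenever $t\geq\theta_{i+1}$. In particular, $z_t=0$ for $t\geq\sup_i\theta_i$, because $P_i\downarrow0$ as $i\to-\infty$. Consequently,
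\[
 |\tau(\tilde y_{k,v}x)|\leq\sum_{i\in\ints}\int_{\theta_{i+1}}^{\theta_i}\|P_ixP_i'\|_1\,dt=\|Sx\|\qquad(x\in\F(M)).
\]
In view of (\ref{half}), this proves the first assertion.

For the second, (\ref{FK}), summation by parts, and (\ref{theta}) give
\begin{align*}
 \|Sx\|&\leq\sum_i(\theta_i-\theta_{i+1})\int_0^{2^i}\mu_s(x)\,ds=\sum_i\theta_i\int_{2^{i-1}}^{2^i}\mu_s(x)\,ds\\
 &\leq N\Av_v\sum_k\int_0^\infty\mu_{s/N}(y_{k,v})\,\mu_{s/N}(x)\,ds=N^2\Av_v\sum_k[x,y_{k,v}].\qedhere
\end{align*}
\end{proof}

\begin{remark}
The number $N$ does not depend on $n$, and $\epsilon_0$ depends on neither $r$ nor $B$. The latter is the reason why no bound on the net in Definition \ref{amdef} will be needed.
\end{remark}

\section{The non-amenability of $\B(X(M))$}

Let $V$ be the disjoint union of the sets $V_n$. An \emph{expanding system} in a Banach space $E$ consists of operators $U_1,\dots,U_4\in\B(E)$ and bounded families $(x_v)_{v\in V}$ in $E$ and $(y_v)_{v\in V}$ in $E^*$ such that
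\[
 \langle x_v,y_v\rangle=1,\qquad U_jx_v=x_{g_jv},\qquad U_j^*y_{g_jv}=y_v.
\]
Given such a system and $\boldsymbol d=\sum_{k=1}^ra_k\otimes b_k\in\B(E)\otimes\B(E)$, set
\[
 \boldsymbol t_v:=\sum_{k=1}^rb_kx_v\otimes a_k^*y_v\in E\otimes E^*.
\]
The map $a\otimes b\mapsto bx_v\otimes a^*y_{g_jv}$ sends $U_j\cdot\boldsymbol d$ to $\boldsymbol t_v$ and $\boldsymbol d\cdot U_j$ to $\boldsymbol t_{g_jv}$. Therefore
\begin{equation}\label{lip}
 \|\boldsymbol t_v-\boldsymbol t_{g_jv}\|_{E\Tensor E^*}\leq\|x_v\|\|y_{g_jv}\|\,\|U_j\cdot\boldsymbol d-\boldsymbol d\cdot U_j\|.
\end{equation}

\begin{theorem}\label{crit}
Let $E$ be a Banach space with nc-l.u.st.\ such that $\B(E)$ is approximately amenable. Then, for each expanding system in $E$, there is $c>0$ such that
\[
 \max_{\sigma,\pm}\bigg\|\sum_{v\in V_n}\pm\lambda_{\sigma v}x_v\bigg\|\geq c\|\lambda\|_2\qquad\text{and}\qquad\max_{\sigma,\pm}\bigg\|\sum_{v\in V_n}\pm\lambda_{\sigma v}y_v\bigg\|\geq c\|\lambda\|_2
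\]
for all $n\in\posints$ and $\lambda\in\ell^2(V_n)$. The maxima are over all permutations $\sigma$ of $V_n$ and all choices of signs.
\end{theorem}

\begin{proof}
Let $C\geq1$ bound the constant of Definition \ref{lust} and all $\|x_v\|$ and $\|y_v\|$. Choose $\boldsymbol d=\sum_{k=1}^ra_k\otimes b_k$ by Lemma \ref{amlem} for $U_1,\dots,U_4$ and $\epsilon=\epsilon_0/C^3$. Set $B:=C^3\sum_k\|a_k\|\|b_k\|$, and let $N$ be as in Proposition \ref{key}. None of these depends on $n$.

Fix $n$. By (\ref{lip}), each $\boldsymbol t_v-\boldsymbol t_{g_jv}$ has projective norm less than $\epsilon_0/C$. Choose finite-dimensional spaces $F\subset E$ and $G\subset E^*$ that contain all $b_kx_v$ and $a_k^*y_v$ with $v\in V_n$, and that are so large that these finitely many estimates hold in $F\Tensor G$. Take $J$ and $J'$ as in Definition \ref{lust}, and set
\[
 x_{k,v}:=Jb_kx_v\qquad\text{and}\qquad y_{k,v}:=J'a_k^*y_v.
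\]
Since $\sum_k\langle b_kx_v,a_k^*y_v\rangle=1$, condition (a) of Proposition \ref{key} holds if $\delta$ is small enough. By (\ref{FK}), for each contraction $w$, the bilinear maps $(x,y)\mapsto(Jx)w(J'y)$ and $(x,y)\mapsto(J'y)w(Jx)$ into $L^1(M)$ have norm at most $C$. So (b) holds as well.

Let $S$ be the map provided by Proposition \ref{key}. There is $k$ such that the operator $W:=SJb_k$, defined on the span of $\{x_v:v\in V_n\}$, satisfies
\[
 \Av_v\|Wx_v\|\geq\frac1{2r}\qquad\text{and}\qquad\|W\|\leq L:=N^2C^2\max_l\|b_l\|\sum_l\|a_l\|.
\]
The mean of $\sum_v|\lambda_{\sigma v}|^2\|Wx_v\|^2$ over all $\sigma$ is $\|\lambda\|_2^2\Av_v\|Wx_v\|^2$. For some $\sigma$, this sum is therefore at least $\|\lambda\|_2^2/(2r)^2$. Now $W$ takes values in the predual of a von Neumann algebra, which has cotype $2$ with a universal constant $K$ (\cite{TJ}). Hence there are signs with
\[
 \frac{\|\lambda\|_2}{2r}\leq K\bigg\|W\sum_v\pm\lambda_{\sigma v}x_v\bigg\|\leq KL\bigg\|\sum_v\pm\lambda_{\sigma v}x_v\bigg\|.
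\]
This is the first estimate. The hypotheses of Proposition \ref{key} are symmetric in the $x_{k,v}$ and the $y_{k,v}$, so the second follows in the same way.
\end{proof}

\begin{corollary}\label{sym}
Let $E$ be a Banach space with nc-l.u.st. Suppose that $E$ contains a complemented copy of a symmetric space $X$ on $\Omega$ that is not $L^2(\Omega)$ with an equivalent norm. Then $\B(E)$ is not approximately amenable.
\end{corollary}

\begin{proof}
We identify $\Omega$, as a measure space, with
\begin{itemize}
\item $V$, if $\Omega=\posints$;
\item the disjoint union of the sets $V_n\times(0,2^{-n})$, if $\Omega=(0,\infty)$;
\item the compact group $\varprojlim V_n$, if $\Omega=(0,1)$.
\end{itemize}
In each case, $g_1,\dots,g_4$ act on $\Omega$ as measure preserving bijections. For $v\in V_n$, let $A_v\subset\Omega$ be the fibre over $v$. For fixed $n$, these $4^n$ sets are disjoint and have the same measure, namely $1$, $2^{-n}$, or $4^{-n}$, respectively. Set
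\[
 U_jf:=f\circ g_j^{-1},\qquad x_v:=\frac{1_{A_v}}{\|1_{A_v}\|_X},\qquad\langle f,y_v\rangle:=\frac{\|1_{A_v}\|_X}{|A_v|}\int_{A_v}f.
\]
The averaging projection onto $X_n:=\operatorname{span}\{x_v:v\in V_n\}$ is contractive. Thus $\|\sum_v\lambda_vx_v\|$ and $\|\sum_v\lambda_vy_v\|$ are mutually dual norms on $\mathbb C^{V_n}$, and both are invariant under permutations and changes of sign. We have obtained an expanding system in $X$, and hence, by complementation, in $E$.

Suppose that $\B(E)$ is approximately amenable. By Theorem \ref{crit} and duality, there is $c>0$ with
\[
 c\|\lambda\|_2\leq\bigg\|\sum_{v\in V_n}\lambda_vx_v\bigg\|_X\leq c^{-1}\|\lambda\|_2\qquad(n\in\posints,\ \lambda\in\ell^2(V_n)).
\]
So the ratio $\|f\|_X/\|f\|_2$ varies by a factor of at most $c^{-2}$ on each $X_n\setminus\{0\}$. Any two dyadic step functions of bounded support (or finitely supported sequences) are equimeasurable with elements of a common $X_n$. The norms of $X$ and $L^2(\Omega)$ are therefore equivalent on such functions and, by monotonicity, on all integrable simple functions. Order continuity or the Fatou property now gives $X=L^2(\Omega)$ with equivalent norms, which is a contradiction.
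\end{proof}

We arrive at our main result.

\begin{theorem}\label{main}
Let $X$ be a symmetric space on $\Omega$, and let $(M,\tau)$ be modelled on $\Omega$. Then $\B(X(M))$ is not approximately amenable. In particular, it is not amenable.
\end{theorem}

\begin{proof}
By Proposition \ref{examples}(i) and Corollary \ref{sym}, it only remains to treat an infinite-dimensional Hilbert space $\Hilbert$. This case is due to Ozawa (\cite{Oza}), and it follows quickly from Lemma \ref{conc}.

An orthonormal family $(x_v)_{v\in V}$ gives an expanding system in $\Hilbert$. Suppose that $\boldsymbol d$ is as in Lemma \ref{amlem} with $\epsilon=\epsilon_0$, and identify $\Hilbert\Tensor\Hilbert^*$ with the trace class. Each $\boldsymbol t_v$ has trace $1$ and rank at most $r$. The average $\bar{\boldsymbol t}$ over $V_n$ equals $4^{-n}\sum_kb_kPa_k$ for an orthogonal projection $P$. Testing against the range projection of $\boldsymbol t_v$ gives $1\leq\|\boldsymbol t_v-\bar{\boldsymbol t}\|_1+r\|\bar{\boldsymbol t}\|_\infty$. By (\ref{lip}) and Lemma \ref{conc},
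\[
 1\leq\kappa\epsilon_0+4^{-n}r\sum_k\|a_k\|\|b_k\|,
\]
which fails for large $n$.
\end{proof}

\begin{corollary}\label{list}
Let $E$ be an infinite-dimensional Banach space of one of the following kinds:
\begin{items}
\item a complemented subspace of $L^p(M)$, where $p\in(1,\infty)$ and $M$ is any von Neumann algebra;
\item the predual of a von Neumann algebra;
\item $\ell^p(F)$, where $p\in[1,\infty)\setminus\{2\}$ and $F$ has nc-l.u.st.
\end{items}
Then $\B(E)$ is not approximately amenable.
\end{corollary}

\begin{proof}
All these spaces have nc-l.u.st. For $p>2$, a closed subspace of $L^p(M)$ either is isomorphic to a Hilbert space or contains a complemented copy of $\ell^p$ (\cite[Theorem 0.2]{RX}). By duality, the same alternative holds for complemented subspaces if $1<p<2$. In case (ii), $E$ contains a complemented copy of $\ell^1$, and in case (iii), one of $\ell^p$. So Corollary \ref{sym} or the Hilbert space case above applies.
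\end{proof}

\begin{remark}
Part (i) contains all infinite-dimensional ${\cal L}^p$-spaces with $p\in(1,\infty)$, and thus the main theorem of \cite{Run}. The hypothesis on $X$ in Corollary \ref{sym} cannot be dropped: the space of \cite{AH} is an ${\cal L}^\infty$-space and so has nc-l.u.st.
\end{remark}

\section{The failure of $n$-amenability for $\B(L^p(M))$}

Our second argument starts from the formal inclusion of $\ell^p$ into $\ell^2$ for $p<2$. This operator was used to obstruct amenability in \cite{GJW}, in \cite{Cho} for $p=1$, and, together with ultrapowers, in \cite{DR}. For $p\in(1,2)$, the approach of \cite{DR} lacked a complementation property for a certain left ideal. We use a submodule instead, and it turns out to be complemented.

We begin with the cohomological part. For commuting $T_1,\dots,T_n$ and $I\subset\{1,\dots,n\}$, write $T_I:=\prod_{j\in I}T_j$.

\begin{lemma}\label{cocycle}
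Let $\A$ be a Banach algebra, and let $G$ be a left Banach $\A$-module with submodules $G_1,\dots,G_n$ that are the ranges of commuting bounded projections $R_1,\dots,R_n$. Let $T_1,\dots,T_n\in\A$ commute and have square zero. Suppose that $x\in G$ and $y\in G^*$ satisfy:
\begin{alphitems}
\item $T_jx\in G_j$ and $T_j^*y\in G_j^\perp$ for $j=1,\dots,n$;
\item $\langle T_Ix,y\rangle$ is $1$ for $I=\{1,\dots,n\}$ and $0$ for all other $I$.
\end{alphitems}
Then $\A$ is not $n$-amenable.
\end{lemma}

\begin{proof}
Let $\mathcal T\subset\B(G)$ be the algebra of operators that leave every $G_j$ invariant. It contains the $R_j$ and the operators given by $\A$. The vectors $x_I:=T_Ix$ and the functionals $y_I:=T_{I^c}^*y$ are biorthogonal. Moreover, $x_I\in G_j$ if $j\in I$, and $y_I\in G_j^\perp$ if $j\notin I$. Hence the rank one projections $P_I:=x_I\otimes y_I$ lie in $\mathcal T$. With $P:=\sum_IP_I$, the operator
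\[
 R_j':=\sum_{I\ni j}P_I+(1-P)R_j(1-P)\in\mathcal T
\]
is again a projection onto $G_j$. It fixes $x_I$ if $j\in I$ and annihilates $x_I$ otherwise. The derivations $D_j(a):=R_j'a-aR_j'$ from $\A$ to $\B(G)$ therefore satisfy
\begin{equation}\label{Dj}
 D_j(T_l)x_I=\delta_{j,l}\,T_jx_I.
\end{equation}

The values of $D_j$ lie in the two-sided ideal of $\mathcal T$ formed by the operators that vanish on $G_j$ and have range in $G_j$. The cup product
\[
 \psi(a_1,\dots,a_n):=D_1(a_1)\cdots D_n(a_n)
\]
is thus a bounded $n$-cocycle with values in
\[
 Y:=\{S\in\B(G,G^{**}):SG_j=0\text{ and }SG\subset G_j^{\perp\perp}\text{ for all }j\}.
\]
This is a weak$^*$ closed submodule of $(G\Tensor G^*)^*$, and hence a dual bimodule.

Define $\omega(S):=\langle Sx,y\rangle$ for $S\in Y$. By (a), $\omega(T_j\cdot S)=\omega(S\cdot T_j)=0$. For a $Y$-valued $n$-cochain $\chi$, consider
\[
 \sum_\sigma\operatorname{sgn}(\sigma)\,\omega\big(\chi(T_{\sigma(1)},\dots,T_{\sigma(n)})\big),
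\]
where $\sigma$ runs over all permutations. This sum vanishes if $\chi$ is a coboundary: $\omega$ kills the two outer terms of the coboundary formula, and the inner terms cancel in pairs because the $T_j$ commute. For $\chi=\psi$, it equals $1$ by (\ref{Dj}) and (b). Hence ${\cal H}^n(\A,Y)\neq0$.
\end{proof}

Fix a free ultrafilter $\U$ on $\posints$. For a Banach space $F$, let $\mathcal N(F)\subset F_\U$ be the closed span of all elements $(S\xi_k)_\U$, where $S$ is a bounded operator from a Hilbert space into $F$ and $(\xi_k)$ is bounded. Clearly, $\mathcal N(F)$ is invariant under $T_\U$ for \emph{every} $T\in\B(F)$.

A sequence $(z_k)$ has an \emph{upper $q$-estimate} if $\|\sum_k\lambda_kz_k\|\leq C\|\lambda\|_q$ for some $C$ and all finitely supported $\lambda$. We note two facts.
\begin{enumerate}
\item[(N1)] If $(z_k)$ in $F$ has an upper $2$-estimate, then $(z_k)_\U\in\mathcal N(F)$.
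\item[(N2)] If $(y_k)$ in $F^*$ has an upper $q$-estimate for some $q\in(2,\infty]$, then $(y_k)_\U$ annihilates $\mathcal N(F)$.
\end{enumerate}
The first is immediate. For the second, let $S$ be as above. Averaging over signs gives $\sum_{k\in K}\|S^*y_k\|^2=O(|K|^{2/q})$ for finite $K\subset\posints$, so that $\|S^*y_k\|\to0$.

We also need two published results.
\begin{itemize}
\item \emph{Raynaud's theorem} (\cite{Ray}). For each von Neumann algebra $M$, there is a von Neumann algebra $\tilde M$, containing $M$ as a unital $^*$-subalgebra, such that $L^q(M)_\U=L^q(\tilde M)$ for all finite $q$. These identifications respect positivity, products, and the two actions of $M$.
\item \emph{The little Grothendieck theorem} (\cite{Haa} for $p=1$, \cite{LX} for $p>1$). Let $p\in[1,2)$ and $\frac1p=\frac12+\frac1s$. For each bounded operator $S$ from a Hilbert space into $L^p(M)$, there is a positive $g\in L^s(M)$ such that $\|S^*y\|^2\leq\|yg\|_2^2+\|gy\|_2^2$ for all $y\in L^{p'}(M)$.
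\end{itemize}

\begin{lemma}\label{corner}
Let $p\in[1,2)$. Then there is a projection $e\in\tilde M$, commuting with $M$, such that
\[
 \mathcal N(L^p(M))=\{z\in L^p(\tilde M):(1-e)z(1-e)=0\}.
\]
\end{lemma}

\begin{proof}
As in \cite{RX}, let $e$ be the supremum of the supports $s(g)\in\tilde M$ of the positive elements $g$ of $L^s(M)\subset L^s(\tilde M)$. These supports form a directed set that is invariant under conjugation by the unitaries of $M$. So $e$ commutes with $M$.

For each such $g$, the space $gL^2(\tilde M)$ lies in $\mathcal N(L^p(M))$, because it is the range of the ultrapower of left multiplication by $g$ on $L^2(M)$. It is dense in $s(g)L^p(\tilde M)$. Hence $eL^p(\tilde M)\subset\mathcal N(L^p(M))$, and likewise $L^p(\tilde M)e\subset\mathcal N(L^p(M))$. This proves one inclusion.

Conversely, let $S$ and $g$ be as in the little Grothendieck theorem. By duality, $S\xi=gh+h'g$ for some $h,h'\in L^2(M)$ of norm at most $\|\xi\|$. Therefore $(S\xi_k)_\U\in gL^2(\tilde M)+L^2(\tilde M)g$ for each bounded sequence $(\xi_k)$. This proves the other inclusion.
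\end{proof}

\begin{theorem}\label{higher}
Let $E$ be one of the following:
\begin{items}
\item a complemented subspace of $L^p(M)$ that contains a complemented copy of $\ell^p$, where $p\in[1,\infty)\setminus\{2\}$ and $M$ is a von Neumann algebra;
\item a $C^*$-algebra that contains a complemented copy of $c_0$ or $\ell^\infty$.
\end{items}
Then $\B(E)$ is not $n$-amenable for any $n\in\posints$.
\end{theorem}

\begin{proof}
Fix $n$, and consider first (i) with $p<2$. For $m\in\posints$, let
\[
 Z_m:=\ell^p_m\oplus_pL^p(\{-1,1\}^m),
\]
where the cube carries the uniform probability measure. Let $\delta_1,\dots,\delta_m$ be the unit vectors of the first summand, and let $r_1,\dots,r_m$ be the coordinate functions in the second. We write $\delta_k^*$ and $r_k^*$ for the same functions regarded as functionals. Define $t\in\B(Z_m)$ by $t\delta_k=r_k$ and by $t=0$ on the second summand. Then $\|t\|\leq1$, $t^2=0$, and $t^*r_k^*=\delta_k^*$.

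Let $Z_m^{\otimes n}$ be the $L^p$-space of the $n$-fold product measure. The $\ell^p$-sum of these spaces over all $m$ is isometric to $\ell^p$. Letting $t$ act in the $j$th variable on each summand gives commuting contractions $T_1,\dots,T_n$ on $\ell^p$ of square zero. For $\boldsymbol k=(k_1,\dots,k_n)$, set
\[
 x_{m,\boldsymbol k}:=\delta_{k_1}\otimes\dots\otimes\delta_{k_n}\qquad\text{and}\qquad y_{m,\boldsymbol k}:=r_{k_1}^*\otimes\dots\otimes r_{k_n}^*
\]
in the $m$th summand and its dual if $m\geq\max_jk_j$, and let both be zero otherwise. In the first case, they satisfy condition (b) of Lemma \ref{cocycle}. If only $k_j$ varies, then $T_jx_{m,\boldsymbol k}$ has an upper $2$-estimate and $T_j^*y_{m,\boldsymbol k}$ has an upper $p'$-estimate, both with constant $1$.

Using the given complementations and extending by zero, we regard the $T_j$ as elements of $\B(E)$, and $\B(E)$ as acting on $L^p(M)$. The vectors and functionals are transported accordingly. The properties just listed persist, with uniform constants.

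Set $F_0:=L^p(M)_\U$ and $F_j:=(F_{j-1})_\U$ for $j=1,\dots,n$. These are $\B(E)$-modules, and $F_j=L^p(M_j)$ with $M_0\subset\dots\subset M_n$. By Lemma \ref{corner}, the submodule $\mathcal N(F_{j-1})$ of $F_j$ is the range of the projection
\[
 R_jz:=z-(1-e_j)z(1-e_j),
\]
where $e_j\in M_j$ commutes with $M_{j-1}$. The same formulae define commuting projections on $G:=F_n$. The range $G_j$ of $R_j$ on $G$ is the iterated ultrapower of $\mathcal N(F_{j-1})$, so it is a submodule.

Define $x\in G$ and $y\in G^*$ from the families $(x_{m,\boldsymbol k})$ and $(y_{m,\boldsymbol k})$ by passing to the ultrapower first in $m$ and then in $k_1,\dots,k_n$, in this order. Condition (b) of Lemma \ref{cocycle} is preserved. The upper estimates in $k_j$ survive the steps in $m,k_1,\dots,k_{j-1}$. At the step in $k_j$, with the later indices fixed, (N1) and (N2) show that $T_j$ sends the vector into $\mathcal N(F_{j-1})$ and that $T_j^*$ sends the functional into $\mathcal N(F_{j-1})^\perp$. The remaining steps turn this into condition (a). By Lemma \ref{cocycle}, $\B(E)$ is not $n$-amenable.

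For (i) with $p>2$, apply this to $E^*$ and use $\B(E)^{\rm op}\cong\B(E^*)$.

For (ii), take $p=1$ above. The $T_j$ are block diagonal with finite blocks, so their transposes act on both $c_0$ and $\ell^\infty$, and thus on $E$. The proof then applies unchanged to the action of $\B(E)^{\rm op}$ on $E^*=L^1(E^{**})$.
\end{proof}

\begin{corollary}
Let $p\in[1,\infty]\setminus\{2\}$, and let $M$ be an infinite-dimensional von Neumann algebra. Then $\B(L^p(M))$ is not $n$-amenable for any $n$. In particular, this holds for $\B(\ell^p)$, $\B(L^p[0,1])$, and $\B(S^p)$.
\end{corollary}

In degree one, a single operator suffices, and no complemented sequence space is required. This allows us to treat arbitrary $C^*$-algebras.

\begin{proposition}\label{cstar}
Let $E$ be an infinite-dimensional $C^*$-algebra. Then $\B(E)$ is not approximately amenable.
\end{proposition}

\begin{proof}
If $E$ contains a complemented copy of $c_0$, then Corollary \ref{sym} applies. Otherwise $E$ is a Grothendieck space, because it has Pe{\l}czy\'nski's property (V) (\cite{Pfi}; see also \cite{GK}). Like every non-reflexive Grothendieck space, it then admits a bounded surjection $q:E\to\ell^2$ (see \cite{GK}).

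Let $\iota:c_0\to E$ be an embedding, and let $T\in\B(E)$ be the composition of $q$, the inclusion $\ell^2\subset c_0$, and $\iota$. Choose a bounded sequence $(z_k)$ in $E$ with $qz_k=\delta_k$, and a bounded sequence $(\phi_k)$ in $E^*$ with $\iota^*\phi_k=\delta_k^*$. Then $(T^*\phi_k)$ has an upper $2$-estimate, $(Tz_k)$ has an upper $\infty$-estimate, and $\langle Tz_k,\phi_k\rangle=1$.

By Lemma \ref{corner}, there is a bounded projection $R$ from $(E^*)_\U$ onto $\mathcal N(E^*)$. Define a bounded functional on $\B(E)\Tensor\B(E)$ by
\[
 \beta(a\otimes b):=\big\langle(b^*)_\U\,R\,(a^*)_\U(\phi_k)_\U,\ (z_k)_\U\big\rangle.
\]
Let $\Delta\boldsymbol d=1$. By (N1) and the invariance of $\mathcal N(E^*)$, the projection $R$ can be omitted when $\beta(T\cdot\boldsymbol d)$ is computed, so $\beta(T\cdot\boldsymbol d)=1$. By (N2), $\beta(\boldsymbol d\cdot T)=0$. Hence $\|T\cdot\boldsymbol d-\boldsymbol d\cdot T\|\geq\|\beta\|^{-1}$ for every such $\boldsymbol d$, and Lemma \ref{amlem} completes the proof.
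\end{proof}

\begin{remark}
The method of this section says nothing about Hilbert space, since $\mathcal N(\Hilbert)=\Hilbert_\U$. Nor have we decided whether $\B(X(M))$ fails to be $n$-amenable for all $n\geq2$ when $X$ is an arbitrary symmetric space.
\end{remark}

\end{document}
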